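# Deligne's counting conjecture for local systems and isocrystals on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Deligne's conjecture that the number of Frobenius-fixed irreducible local systems with prescribed local monodromy, on a curve over a finite field, has the form of a Lefschetz fixed point formula. We also prove his conjecture that this number is divisible by the class number. The rank, the characteristic and the ramification are arbitrary. We determine the leading term, whose exponent is half the dimension of parabolic cohomology. The same results hold for overconvergent isocrystals, and they imply the $p$-adic analogue of Katz's rigidity criterion for $F$-isocrystals over finite fields.

## 1. Results

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $k=\mathbb F_q$, of characteristic $p$. Let $S\subset X$ be a finite closed set and $j:U=X\setminus S\hookrightarrow X$. A subscript $m$ denotes base change to $k_m=\mathbb F_{q^m}$, a bar denotes base change to $\bar k$, and $F$ is Frobenius.

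Fix $\ell\ne p$. For each $s\in\bar S$, fix an $n$-dimensional $\overline{\mathbb Q}_\ell$-representation $\mathcal R_s$ of the inertia group $I_s$, with $F^*\mathcal R_{F(s)}\cong\mathcal R_s$. Let $E$ be the set of isomorphism classes of irreducible rank $n$ local systems on $\bar U$ with local monodromies $\mathcal R_s$. Put
$$E_m=\{V\in E: F^{m*}V\cong V\},\qquad N(m)=|E_m|.$$
Elements of $\bigcup_m E_m$ are called *periodic*. A *Weil number* is an algebraic number whose complex absolute values all equal $q^{w/2}$, for some $w\in\mathbb Z$.

**Theorem A.** There are finitely many integers $a_i$ and Weil numbers $\beta_i$, the latter algebraic integers, such that
$$N(m)=|\mathrm{Pic}^0_X(k_m)|\cdot\sum_i a_i\beta_i^m\qquad\text{for all }m\ge1 .$$
In particular, $\exp\sum_m N(m)t^m/m$ is a rational function.

This proves Conjectures 2.15(i) and 6.3 of Deligne [De2], with no tameness or genericity assumption.

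Write $\mathrm{Ar}$ for the Artin conductor. For $V\in E$, the parabolic cohomology $H^1(\bar X,j_*\mathrm{End}\,V)$ is a symplectic space of dimension
$$2d=2+(2g-2)n^2+\sum_{s\in \bar S}\mathrm{Ar}(\mathrm{End}\,\mathcal R_s).\tag{1}$$

**Theorem B.** If $N(m)\neq0$ for one $m$, then
$$N(m)=q^{dm}+O\big(q^{(d-1/2)m}\big).$$

For the $p$-adic version, let the $\mathcal R_s$ be a Frobenius-stable family of differential modules over the Robba rings. Let $N(m)$ count the irreducible overconvergent $\overline{\mathbb Q}_p$-isocrystals of rank $n$ on $U$ that have these Robba fibres and admit a $q^m$-Frobenius structure.

**Theorem C.** Theorems A and B hold for isocrystals. Consequently, let $M$ be an absolutely irreducible overconvergent isocrystal on an open subset of $\mathbb P^1_k$ that admits a Frobenius structure. Then $M$ is physically rigid if and only if its parabolic cohomology $H^1_p(\mathrm{End}\,M)$ vanishes.

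### Previous results

Deligne's conjecture grew out of Drinfeld's count for $n=2$ and $S=\emptyset$ [Dr1]. The Lefschetz form was known in the following cases:

- principal unipotent monodromy at two or more places (Deligne–Flicker [DF]), or at one place in rank two (Flicker [Fl]);
- tame semisimple monodromy in general position, either split (Arinkin, see [De2, §3]) or regular (Yu [Yu2]);
- no ramification, in every rank (Yu [Yu1]);
- tame ramification in rank two, for $p\ne2$ (Yu [Yu3]).

The paper [Yu3] also mentions methods for some special wild cases. These results come from explicit trace formula computations and give explicit formulas. Oh and Shimizu [OS] constructed moduli stacks of isocrystals and recovered the count in rank one.

For $\ell$-adic sheaves, the rigidity criterion is due to Katz [Ka2] and Fu [Fu]. For isocrystals, Crew [Cr] proved that vanishing of $H^1_p$ implies physical rigidity. Agrawal [Ag] identified $H^1_p$ with the tangent space to deformations with fixed Robba fibres, and asked for the converse. Theorem C gives the converse for $F$-isocrystals over finite fields. More generally, it shows that the dimension of this tangent space governs the number of $F$-isocrystals with the given Robba fibres.

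We do not address Deligne's finer predictions. These concern the shape of the $\beta_i$ in the tame case, Euler characteristics, and a cohomology theory realizing the formula.

### Method

We approximate the projector onto the relevant cusp forms by Hecke operators of geometric origin, with error $O(q^{-Am})$ for any $A$. This gives an asymptotic expansion of $N(m)$ in Weil numbers. Integrality then makes the expansion exact.

The lower bound in Theorem B comes from a generic vanishing theorem on $U^r$, for local systems of any rank (§8).

Viewing Hecke operators as geometric kernels follows Kontsevich [Ko]. Multipliers isolating the cuspidal spectrum occur in [BLZZ]. The integrality step is in the spirit of Borel and Dwork.

## 2. Conventions and results used

Adding a point with trivial monodromy, we assume $S\neq\emptyset$. We also assume that a periodic point exists, since otherwise there is nothing to prove. Each $\mathcal R_s$ is then a direct sum of representations $\tau\otimes J_a$. Here $\tau$ is irreducible with finite image, and $J_a$ is a unipotent Jordan block of size $a$.

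Identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$, and write $Q=q^m$. Implied constants are independent of $m$. In §§3–6 they are also independent of the varying local systems.

Purity of lisse Weil sheaves refers to the chosen identification. *Mixed* is meant in the sense of [De1], so the Frobenius eigenvalues of a mixed sheaf are Weil numbers. The trace function of $\mathcal K$ is $t_{\mathcal K}$.

Besides the formalism of [De1] and [BBD], we use the following results.

**(W)** [De1, 1.8.4 and 3.2.3] Let $V$ be lisse and pure of weight $0$ on an open subset of $X_m$. Then $H^i(\bar X,j_*V)$ is pure of weight $i$. Each summand $J_a$ of $V|_{I_s}$ contributes one eigenvalue of weight $1-a$ to $V^{I_s}$.

**(L)** [La, VI.9, VII.5, VII.6] Irreducible Weil sheaves on open subsets of $X_m$ correspond to cuspidal representations of general linear groups, compatibly with the local correspondence. Those with determinant of finite order are pure of weight $0$ and have algebraic Frobenius eigenvalues.

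The set $E_m$ consists of geometrically irreducible Weil sheaves modulo constant twists. An irreducible Weil sheaf is geometrically irreducible exactly when it has no nontrivial constant self-twist. So (L) shows that $N(m)$ is independent of $\ell$.

**(S)** [MW1, MW2] The automorphic $L^2$-space of $GL_n$ is a sum of direct integrals of representations induced from unitary discrete representations of Levi subgroups. A discrete representation is the Langlands quotient of $\pi|\cdot|^{(b-1)/2}\times\dots\times\pi|\cdot|^{(1-b)/2}$, with $\pi$ unitary cuspidal. Cuspidal representations have multiplicity one.

**(N)** [JPSS] Let $K_1(D)$ be the group of integral adelic matrices whose last row is congruent to $(0,\dots,0,1)$ modulo $D$. A cuspidal representation has a nonzero $K_1(D)$-fixed vector exactly when its conductor is at most $D$. If the conductor equals $D$, the fixed space is a line.

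**(dJ)** (de Jong's conjecture [dJ], proved by Gaitsgory [Ga].) Let $\mathbb F$ be a finite field of characteristic $\ell\neq2,p$. Every continuous representation $\pi_1(U_m)\to GL_n(\mathbb F[[t]])$ has finite image on $\pi_1(\bar U)$.

We use (dJ) only for the lower bound in Theorem B.

## 3. Cutting out $E$ with $L$-functions

Let $D=\sum_s\mathrm{Ar}(\mathcal R_s)\,s$, a divisor defined over $k$. Let $\Sigma_m$ be the set of rank $n$ Weil sheaves on $U_m$ of the form
$$V=\bigoplus_i\bigoplus_{\nu=0}^{b_i-1}V_i\Big(\nu-\frac{b_i-1}2\Big),$$
where each $V_i$ is irreducible, pure of weight $0$, and of conductor at most $D$. The Frobenius traces of $V^\vee$ are the complex conjugates of those of $V$.

Put $\Sigma=\bigsqcup_m\Sigma_m$. Let $\Sigma^{\rm irr}\subset\Sigma$ consist of the geometrically irreducible sheaves. Let $\Sigma^E\subset\Sigma^{\rm irr}$ consist of those whose restriction to $\bar U$ lies in $E$.

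For a lisse sheaf $\mathcal G$ with finite monodromy on a locally closed $k$-subvariety $Y\subset U^2$, set
$$L_{\mathcal G}(V,t)=L\big(Y_m,\ \mathcal G\otimes(V\boxtimes V^\vee),\ t\big).$$
Let $\mathcal A$ be the ring of functions on $\Sigma$ generated **over $\mathbb Z$** by $Q^{\pm1/2}$ and the coefficients of all the $L_{\mathcal G}$. It contains the coefficients of $1/L_{\mathcal G}$. It is stable under complex conjugation, which dualizes $\mathcal G$ and swaps the factors of $U^2$. By the Euler product, each element of $\mathcal A$ is $O(Q^C)$ for some $C$.

Call a function *approximable* if, for every $A$, it differs from some element of $\mathcal A$ by $O(Q^{-A})$. Such functions form a ring. Call $B\subset\Sigma$ *good* if its indicator function $1_B$ is approximable. Good sets form a Boolean algebra.

We will use the following criterion:

$(*)$ If $f$ is approximable and $f=1_B+O(Q^{-1/2})$, then $B$ is good.

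Indeed, replacing $f$ by $3f^2-2f^3$ turns an error $O(Q^{-A})$ into $O(Q^{-2A})$, and we can iterate.

**Proposition 1.** The set $\Sigma^E$ is good.

*Proof.* **Step 1: $\Sigma^{\rm irr}$ is good.**

Let $w=w(V)$ be the largest weight of $V$, let $V^{\rm top}$ be the summand of that weight, and put $e=e(V)=\dim\mathrm{End}_{\bar U}V^{\rm top}\geq1$. Only finitely many pairs $(w,e)$ occur. The set $\Sigma^{\rm irr}$ is defined by $(w,e)=(0,1)$.

The Betti numbers of $V\otimes V^\vee$ are bounded, by the Grothendieck–Ogg–Shafarevich formula. The summand of $V$ of lowest weight is $V^{\rm top}(w)$. Therefore $H^2_c(\bar U,V\otimes V^\vee)$ has exactly $e$ eigenvalues of weight $2w+2$. All other eigenvalues on $H_c^*$ have weight at most $2w+1$.

Take $\mathcal G$ to be the constant sheaf on the diagonal, and write $1/L_{\mathcal G}=\sum c_\nu t^\nu$. Then, coefficientwise,
$$\sum_\nu c_\nu(V)\,Q^{-\nu(w+1)}t^\nu=\prod_{i=1}^{e}(1-u_it)+O(Q^{-1/2}),\qquad |u_i|=1.$$

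Let $B$ be a nonempty good set, and let $(w,e)$ now be the lexicographically largest pair occurring on $B$. Consider the approximable function
$$1_B\,|c_e|^2\,Q^{-2e(w+1)}.$$
It is $1+O(Q^{-1/2})$ on the subset of $B$ with this pair, and $O(Q^{-1/2})$ elsewhere. That subset is good by $(*)$. Starting from $B=\Sigma$, remove it and repeat. This shows that every level set of $(w,e)$ is good.

**Step 2: weights can be detected.**

Suppose that on $\Sigma^{\rm irr}$ the series $1/L_{\mathcal G}=\sum c_\nu t^\nu$ is a polynomial of bounded degree, whose reciprocal roots have bounded integer weights. We claim that the level sets of the multiset of these weights are good.

List the weights in decreasing order and pad the list with $-\infty$. Let $B\subset\Sigma^{\rm irr}$ be a nonempty good set. Let $(w_1,w_2,\dots)$ be the lexicographically largest list occurring on $B$, and let $\nu_1<\nu_2<\cdots$ be the indices with $w_\nu>w_{\nu+1}$. Put $B_0=B$. Let $B_i\subset B$ be the subset where the first $\nu_i$ weights agree with this list.

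On $B_{i-1}$, maximality shows that a product of $\nu_i$ reciprocal roots has weight at most $w_1+\dots+w_{\nu_i}$. On $B_i$ exactly one product attains this weight. On $B_{i-1}\setminus B_i$ none does. Hence
$$1_{B_{i-1}}\,|c_{\nu_i}|^2\,Q^{-(w_1+\dots+w_{\nu_i})}=1_{B_i}+O(Q^{-1/2}).$$
By $(*)$, every $B_i$ is good. The last one is the level set of the list. Remove it and repeat.

**Step 3: local monodromy can be detected.**

Fix $s\in\bar S$ and an irreducible constituent $\tau$ of $\mathcal R_s$. There are a nonempty open $U'\subsetneq U$ over $k$ and a lisse sheaf $W$ with finite monodromy on $\bar U'$ such that:

- $W|_{I_s}\cong\tau^\vee$;
- at every other point of $\bar X\setminus\bar U'$, all slopes of $W$ exceed $\deg D$.

To construct $W$, take the Katz–Gabber extension of $\tau^\vee$ to $\mathbb G_m$ [Ka1] and pull it back by a function with a simple pole at $s$. Then twist by the Artin–Schreier sheaf of a function that is regular on $\bar U'\cup\{s\}$ and has poles of large order, prime to $p$, at all the other points.

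For $V\in\Sigma^{\rm irr}$, the sheaf $V\otimes W$ is totally wild at those other points. So its only compactly supported cohomology is $H^1_c$, and there is an exact sequence
$$0\to(V\otimes W)^{I_s}\to H^1_c(\bar U',V\otimes W)\to H^1(\bar X,j_*(V\otimes W))\to0 .$$

Descend $W$, with finite monodromy, to some $k_\delta$. Let $P_W(V)=\sum z^{\rm weight}$, summed over the Frobenius eigenvalues on $H^1_c$. By (W), the coefficient of $z^{1-a}$ for $a\ge1$ is the multiplicity of $\tau\otimes J_a$ in $V|_{I_s}$.

By (W) and the Grothendieck–Ogg–Shafarevich formula, $P_W$ takes a constant value $P$ on $\Sigma^E$. Put $W_i=F^{i*}W$ for $i\in\mathbb Z/\delta$. Since $F^*$ permutes $E$, we also have $P_{W_i}=P$ on $\Sigma^E$.

The two sheaves
$$\bigoplus_{i,i'}W_i\boxtimes W_{i'}^\vee\qquad\text{and}\qquad\bigoplus_iW_i\boxtimes W_i^\vee$$
descend to $k$ with finite monodromy. By Künneth they satisfy the hypothesis of Step 2. Their weight polynomials are $(\sum_i P_{W_i})^2$ and $\sum_i P_{W_i}^2$. So the conditions
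$$\sum_iP_{W_i}=\delta P,\qquad\sum_iP_{W_i}^2=\delta P^2$$
define a good set $B_{s,\tau}\subset\Sigma^{\rm irr}$ containing $\Sigma^E$.

On $B_{s,\tau}$ we have $\sum_i(P_{W_i}-P)^2=0$, and hence $P_W=P$. Thus each $\tau\otimes J_a$ has the same multiplicity in $V|_{I_s}$ as in $\mathcal R_s$. Both representations have dimension $n$, so $\Sigma^E$ is the finite intersection of the $B_{s,\tau}$. ∎

## 4. Hecke operators

For $y=(x_1,x_1',\dots,x_u,x_u')\in U^{2u}(k_m)$, put
$$t_V(y)=\prod_{i=1}^u t_V(x_i)\,t_{V^\vee}(x_i').$$
This is unchanged by constant twists, so it is defined for $V\in E_m$.

**Proposition 2.** For every $u\ge0$ and $A>0$, there is a $\mathbb Z$-linear combination $\mathcal K$ of mixed sheaves on $U^{2u}$ such that
$$\sum_{V\in E_m}t_V(y)=t_{\mathcal K}(y)+O(Q^{-A}),$$
uniformly in $m$ and $y\in U^{2u}(k_m)$.

The proof occupies this section.

### 4.1. The spectrum

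Let $\mathrm{Bun}$ be the stack of rank $n$ bundles $\mathcal E$ with a surjection $\mathcal E\to\mathcal O_D$. Its $k_m$-points form the adelic double quotient of level $K_1(D)$. Choose an idele $\mathfrak a$ of degree one. We regard $\mathcal H_m=L^2(\mathrm{Bun}^0(k_m))$ as the part of $L^2(\mathrm{Bun}(k_m)/\mathfrak a^{\mathbb Z})$ of degree $0$ modulo $n$.

For a Hecke operator $T$ at the places of $U_m$, let $\widehat T(V)$ be its Satake transform evaluated on the Frobenius classes of $V$.

*On each fibre of the spectral decomposition, $T$ acts by $\widehat T(V)$ for some $V\in\Sigma_m$.* Given (S) and (L), only the conductor bound needs checking.

Work at one place. A nonzero $K_1(D)$-fixed vector in a representation induced from $\bigotimes\pi_i$ is nonzero at some integral matrix $\kappa$. The group $\kappa K_1(D)\kappa^{-1}$ is the stabilizer of a row vector modulo $D$. Write each block of this vector as a multiple of a primitive vector. The stabilizer then contains a product of conjugates of the groups $K_1(D)$ of the blocks. By (N), each $\pi_i$ has conductor at most $D$.

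Let $\Pi$ be the orthogonal projector onto the cusp forms with parameter in $\Sigma^E$. These parameters do not occur in the non-cuspidal spectrum.

Each $V\in E_m$ has exactly $n$ Weil structures whose determinant is trivial on $\mathfrak a$. By (N), they contribute $n$ independent newforms $\zeta^{\deg}\phi$, where $\zeta^n=1$. The span of these forms is graded by degree modulo $n$, with one dimension in each degree.

So $\Pi$ preserves $\mathcal H_m$. If $T_y$ is the Hecke operator with $\widehat T_y(V)=t_V(y)$, then
$$\mathrm{Tr}(\Pi T_y\mid\mathcal H_m)=\sum_{V\in E_m}t_V(y).\tag{2}$$

### 4.2. The support of cusp forms

Let $\Omega\subset\mathrm{Bun}^0$ be the open substack where consecutive Harder–Narasimhan slopes differ by at most $2g+\deg D$. It is of finite type and independent of $m$.

Outside $\Omega$, some Harder–Narasimhan subbundle $\mathcal E'$ satisfies
$$H^1\big(X_m,\mathcal Hom(\mathcal E/\mathcal E',\mathcal E')(-D)\big)=0.$$
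At such a point, an automorphic function of level $K_1(D)$ equals one of its constant terms. So cusp forms vanish there, and on $\mathcal H_m$ we have $\Pi=1_\Omega\Pi=\Pi1_\Omega$.

The Quot construction gives $\Omega=[\Theta/G]$, with $\Theta$ quasi-projective and $G$ a general linear group. In particular, $\dim 1_\Omega\mathcal H_m=O(Q^{\dim\Theta})$.

### 4.3. Truncated traces

**Lemma 3.** Let $f\in\mathcal A$. There are degree-preserving Hecke operators $T_{f,y}$, with $\widehat T_{f,y}(V)=f(V)t_V(y)$, such that
$$(m,y)\longmapsto|G(k_m)|\cdot\mathrm{Tr}(1_\Omega T_{f,y}1_\Omega)$$
is the trace function of a $\mathbb Z$-linear combination of mixed sheaves on $U^{2u}$.

*Proof.* By linearity and half-integral Tate twists, we may take $f=\prod_i[t^{\nu_i}]L_{\mathcal G_i}$. Put $\nu=\sum\nu_i$. The group $\Gamma=\prod\mathfrak S_{\nu_i}$ acts on $U^I=(U^2)^\nu\times U^{2u}$, trivially on the last factor.

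Extend the $\mathcal G_i$ by zero, and let $\mathcal G$ be the pullback to $U^I$ of $\boxtimes_i\mathcal G_i^{\boxtimes\nu_i}$. Let $V_x$ be the stalk of $(V\boxtimes V^\vee)^{\boxtimes(\nu+u)}$ at $x$. Expanding each $L$-function as an exponential gives
$$f(V)t_V(y)=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\ \sum_{\substack{x\mapsto y\\ \gamma F^mx=x}}\mathrm{Tr}(\gamma F^m|\mathcal G_x)\,\mathrm{Tr}(\gamma F^m|V_x).\tag{3}$$

Stratify $U^I$ by the partition $P$ of $I$ that records which coordinates are equal. A point of the stratum $U_P$ is a tuple of distinct points $(x_b)_{b\in P}$. Decomposing tensor products of representations of $GL_n$ gives
$$V_x=\bigoplus_{\lambda=(\lambda_b)}M_{P,\lambda}\otimes\bigotimes_{b\in P}\mathbf S_{\lambda_b}(V_{x_b}).$$
Here $\mathbf S_{\lambda_b}$ is the irreducible representation of highest weight $\lambda_b$. The multiplicity spaces $M_{P,\lambda}$ do not depend on $V$ or $x$, and $\Gamma$ permutes them.

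At a closed point $v$ with residue field of order $q_v$, let $T_{v,\mu}$ be the double coset operator of a dominant weight $\mu$. The Satake isomorphism gives
$$\mathrm{Tr}(\mathrm{Frob}_v\mid\mathbf S_\lambda V)=\sum_\mu c_{\lambda\mu}(q_v^{1/2})\,\widehat T_{v,\mu}(V).$$
The $c_{\lambda\mu}\in\mathbb N[z^{\pm1}]$ are normalized Kostka–Foulkes polynomials and do not depend on $v$ [Ma1, III.6 and V.3].

Let $C_{\lambda\mu}$ be the sum of half-integral Tate twists on which $F^i$ has trace $c_{\lambda\mu}(q^{i/2})$ for all $i$. For a tuple $\mu=(\mu_b)$, put
$$M'_{P,\mu}=\bigoplus_\lambda M_{P,\lambda}\otimes\bigotimes_bC_{\lambda_b\mu_b}.$$

If $\gamma F^mx=x$, the cycles of $\gamma$ on $P$ correspond to distinct closed points $v$ of $U_m$, with length equal to degree. Consequently
$$\mathrm{Tr}(\gamma F^m|V_x)=\sum_{\gamma\mu=\mu}\mathrm{Tr}(\gamma F^m|M'_{P,\mu})\,\widehat T_{x,\mu}(V),\qquad T_{x,\mu}=\prod_vT_{v,\mu_v}.$$
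Substituting in (3) defines $T_{f,y}$. Only finitely many $\mu$ occur, and all have total degree zero.

Let $Z_{P,\mu}\to U_P$ be the quasi-projective scheme whose fibre over $x$ classifies:

- a point $\theta\in\Theta$;
- a modification $\mathcal E'$ of $\mathcal E_\theta$, of type $\mu_b$ at each $x_b$;
- an isomorphism $\mathcal E'\cong\mathcal E_\theta$ respecting the level structure.

The diagonal entry of $T_{x,\mu}$ at $\mathcal E$ counts the modifications that are isomorphic to $\mathcal E$. The class of $\mathcal E$ has $|G(k_m)|/|\mathrm{Aut}\,\mathcal E|$ preimages in $\Theta(k_m)$. Hence $|G(k_m)|\,\mathrm{Tr}(1_\Omega T_{x,\mu}1_\Omega)$ is the number of fixed points of $\gamma F^m$ in the fibre over $x$.

Let $\mathcal F$ be the $\Gamma$-equivariant mixed sheaf on $Z=\bigsqcup Z_{P,\mu}$ given by $\mathcal G\otimes M'_{P,\mu}$. Let $\pi:Z\to U^{2u}$ be the projection. Apply the Grothendieck trace formula to each $\gamma F^m$ and average over $\Gamma$. The required function is the trace function of $\sum_i(-1)^i(R^i\pi_!\mathcal F)^\Gamma$. ∎

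*Proof of Proposition 2.* By Proposition 1, for any $A'$ there is $f\in\mathcal A$ with
$$(f-1_{\Sigma^E})(V)\,t_V(y)=O(Q^{-A'}),$$
uniformly in $V$ and $y$. By §4.1, the operator norm of $T_{f,y}-\Pi T_y$ is $O(Q^{-A'})$. By (2) and §4.2,
$$\sum_{V\in E_m}t_V(y)=\mathrm{Tr}(1_\Omega T_{f,y}1_\Omega)+O(Q^{\dim\Theta-A'}).$$
Now apply Lemma 3. The factor $1/|G(k_m)|$ is a power series in $Q^{-1}$ with integer coefficients, which we truncate far enough out. ∎

## 5. Proof of Theorem A

Put $h(m)=|\mathrm{Pic}^0_X(k_m)|$ and $a(m)=N(m)/h(m)$.

By class field theory, the rank one local systems on $\bar X$ fixed by $F^m$ form the dual group of $\mathrm{Pic}^0_X(k_m)$. This group acts on $E_m$ by tensor product. Taking determinants shows that stabilizers are killed by $n$, so their orders divide $n^{2g}$. Therefore
$$n^{2g}a(m)\in\mathbb Z.\tag{4}$$

We have $1/h(m)=Q^{-g}\prod_{i=1}^{2g}(1-\alpha_i^{-m})^{-1}$, where the $\alpha_i$ are Weil numbers of weight one. Expand this product and use Proposition 2 with $u=0$. We obtain
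$$a(m)=b(m)+o(1),\qquad b(m)=\sum_ia_i\beta_i^m.$$
The sum is finite, the $a_i$ are nonzero integers, and the $\beta_i$ are distinct Weil numbers with $|\beta_i|\geq1$.

**Equality for large $m$.** Choose a squarefree polynomial $\sum_\nu p_\nu z^\nu\in\mathbb Z[z]$ whose roots are the conjugates of the $\beta_i$. The sequence $\sum_\nu p_\nu\, a(m+\nu)$ tends to zero. By (4), it is eventually zero.

So $a(m)-b(m)$ is eventually a linear combination of $m$-th powers of numbers of modulus at least one. It tends to zero, so its coefficients vanish, by the Vandermonde determinant. Thus $a(m)=b(m)$ for all large $m$.

By (4), $b(m)$ is bounded at every finite place. By Vandermonde again, so is each $\beta_i^m$. Hence the $\beta_i$ are algebraic integers.

**Equality for all $m$.** Put $N'(m)=h(m)b(m)$. This is an integer combination of $m$-th powers of algebraic integers in some number field. Fix $m$, and let $p'$ be a large prime that splits completely in this field. Then
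$$N(m)\equiv N(mp')=N'(mp')\equiv N'(m)\pmod{p'}.$$
The first congruence holds because the orbits of $F^m$ on $E_{mp'}$ have size $1$ or $p'$. The second is Fermat's little theorem. There are infinitely many such primes, so $N(m)=N'(m)$. ∎

## 6. The upper bound

**Proposition 4.** We have $N(m)\le(1+o(1))\,Q^d$.

*Proof.* Give each $V\in E_m$ a Weil structure of weight $0$, and write
$$L(X_m,j_*(V\otimes V'^\vee),t)=\sum_\nu c_\nu(V,V')\,t^\nu .$$
Regard $c_\nu$ as a matrix indexed by $E_m$, with $c_\nu=0$ for $\nu<0$. We first show that, for fixed $\nu\geq 0$,
$$\mathrm{rank}\,c_\nu\le(1+o(1))\,Q^\nu.\tag{5}$$

By Cauchy's identity, the coefficient of $t^\nu$ in the Euler product over $U_m$ is a sum of matrices of rank at most one. They are indexed by the families of partitions $(\lambda_v)$ with $\sum_v|\lambda_v|\deg v=\nu$. The number of these families is the coefficient of $t^\nu$ in $\prod_{i\ge1}Z(U_m,t^i)$, where $Z$ is the zeta function. This coefficient is $(1+o(1))Q^\nu$.

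Now let $v\in S_m$. The representation $\mathcal R_s$ determines the indecomposable summands of the Frobenius-semisimplified Weil–Deligne representation of $V$ at $v$, up to unramified twists $z_i(V)$. So each coefficient of the local $L$-factor is a polynomial of bounded degree in the ratios $z_i(V)/z_{i'}(V')$. It is therefore a matrix of bounded rank. Rank is submultiplicative under entrywise products, so (5) follows.

Likewise, each local $\varepsilon$-factor is a constant times a monomial in these ratios. By Laumon's product formula [Lau], the global constant $\varepsilon(V,V')$ is a matrix of rank one. Its entries have modulus $Q^{d-1}$.

For $V\neq V'$, the $L$-function is a polynomial of degree $2d-2$, because $V\otimes V'^\vee$ and $\mathrm{End}\,V$ have the same local monodromy. The functional equation shows that the matrix
$$c_d(V,V')-Q^{2-d}\,\varepsilon(V,V')\,c_{d-2}(V',V)$$
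vanishes off the diagonal.

By (W), $c_\nu(V,V)=(1+o(1))Q^\nu$ for $\nu\ge 0$. So the diagonal entries are $(1+o(1))Q^d$, and for large $m$ the matrix has rank $N(m)$. By (5), its rank is at most $(1+o(1))Q^d$. ∎

## 7. A family with dense periodic points

For the lower bound we may enlarge $k$ and, by (L), change $\ell$.

Let $G_s$ be the finite image of $I_s$ in the semisimplification of $\mathcal R_s$. Consider primes $\ell>2n$ dividing neither $p$ nor any $|G_s|$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$, with residue field $\mathbb F$.

Call a representation of $I_s$ over a coefficient ring *standard* if it is a direct sum of representations $\tau\otimes J_a$, with $\tau$ an absolutely irreducible representation of $G_s$.

Every representation over $\mathbb F$ that factors through $G_s\times\mathbb Z_\ell(1)$ is standard. Up to isomorphism, it has a unique standard lift to $\mathcal O$. The endomorphism ring of this lift is free and commutes with base change, since $\mathrm{Hom}(J_a,J_b)$ is free of rank $\min(a,b)$ over any coefficient ring.

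In the next lemma, the smoothness argument follows [Fu] and [Ag]. The density argument is Drinfeld's [Dr2].

**Lemma 5.** Let $W_0$ be a lisse $\mathbb F$-sheaf on $U$ of rank at most $n$, absolutely irreducible on $\bar U$, with standard local monodromies. Let $\rho_s$ be their standard lifts.

1. The deformations of $W_0|_{\bar U}$ whose local monodromies are base changes of the $\rho_s$ are prorepresented by a power series ring $R$ over $\mathcal O$.
2. At each $\overline{\mathbb Z}_\ell$-point $W$, the Kodaira–Spencer map identifies the tangent space of $R[1/\ell]$ with $H^1(\bar X,j_*\mathrm{End}\,W)$.
3. Some $\overline{\mathbb Z}_\ell$-point is fixed by $F$. The periodic ones are Zariski dense in $\mathrm{Spec}\,R$.

*Proof.* (1) Automorphisms of base changes of $\rho_s$ lift along surjections of Artin rings. So Schlessinger's criterion applies and gives $R$. Its tangent space over $\mathbb F$ is $H^1(\bar X,j_*\mathrm{End}\,W_0)$; call the dimension $h$.

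Liftings along a small extension exist étale locally on $\bar X$ and are locally isomorphic. So obstructions lie in $H^2(\bar X,j_*\mathrm{End}\,W_0)$.

The trace maps this group isomorphically to $H^2(\bar X,\mathbb F)$, and carries an obstruction to the obstruction for the determinant. The allowed deformations of the determinant are its Teichmüller lift times characters of $\pi_1(\bar X)^{{\rm ab},\ell}\cong\mathbb Z_\ell^{2g}$. These are unobstructed. Hence $R=\mathcal O[[z_1,\dots,z_h]]$.

(2) By absolute irreducibility, $R$ is topologically generated by traces. So the Kodaira–Spencer map is injective. It lands in parabolic cohomology, because the local monodromy is constant.

Reduction preserves the Swan conductor and the rank of the invariants of $\mathrm{End}\,\rho_s$. By the Grothendieck–Ogg–Shafarevich formula, the target therefore has dimension $h$.

(3) By uniqueness of standard lifts, $F$ acts on $R$ as an automorphism. Put $\mathfrak I_m=(F^mz_i-z_i)_i$ and $R_m=R/\mathfrak I_m$.

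Suppose $R_m\otimes\mathbb F$ has positive dimension. Then there is a nonconstant local homomorphism $R_m\to\mathbb F'[[t]]$, with $\mathbb F'$ finite. The resulting representation of $\pi_1(\bar U)$ is fixed by $F^m$, so it extends to $\pi_1(U_m)$. By (dJ) its traces on $\pi_1(\bar U)$ are constant, a contradiction.

Thus $R_m$ is finite over $\mathcal O$. It is cut out by $h$ equations, so it is also flat. In particular, $R_1$ has a $\overline{\mathbb Z}_\ell$-point.

At a point $W$ of $R_m[1/\ell]$, the space in (2) is pure of weight one, so it has no nonzero $F^m$-invariants. Hence $R_m$ is reduced. A function vanishing at all periodic points therefore lies in every $\mathfrak I_m$.

Finally, let $\mathfrak m$ be the maximal ideal of $R$. The automorphism $F$ has finite order on each finite ring $R/\mathfrak m^i$. So $\bigcap_m\mathfrak I_m=0$. ∎

**Lemma 6.** After enlarging $k$ and changing $\ell$, there is a family as in Lemma 5 all of whose $\overline{\mathbb Z}_\ell$-points lie in $E$.

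*Proof.* We adapt an argument of Drinfeld [Dr3, Appendix E].

Enlarge $k$ so that some $V_0\in E$ is defined over $k$, with determinant of finite order. By (L), it has a companion for every $\ell\neq p$. Now replace $k$ by $k_{n!}$. By Clifford theory, for every $\ell$ the composition factors of the reduction of $V_0$ over $\overline{\mathbb F}_\ell$ are geometrically irreducible. For large $\ell$ their local monodromies are standard.

By Lemma 5(3), these factors lift to geometrically irreducible sheaves on $U$ with standard local monodromies. The ranks and conductors of the lifts are bounded independently of $\ell$. Up to constant twists there are only finitely many cuspidal representations of bounded rank and conductor, as in §4.2.

Hence there is a fixed list of compatible systems $W_1,\dots,W_e$ with the following property. For infinitely many $\ell$, the lifts are constant twists of the $W_i$ by $\ell$-adic units.

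Consider the equations, in unknown units $\alpha_1,\dots,\alpha_e$,
$$\det(1-t\,\mathrm{Frob}_v|V_0)=\prod_i\det(1-t\,\alpha_i^{\deg v}\mathrm{Frob}_v|W_i)\qquad(v\in|U|).$$
They have algebraic coefficients, and they are solvable modulo primes above infinitely many $\ell$.

They are therefore solvable over $\overline{\mathbb Q}$. Otherwise, by the Nullstellensatz, finitely many of them would generate the unit ideal, and this would persist modulo all large primes.

By Chebotarev's theorem, $V_0$ is a direct sum of constant twists of the $W_i$. So $e=1$ and $W_1\cong V_0$ on $\bar U$. For any of these $\ell$, the family through $W_1$ has local monodromies $\mathcal R_s$. Its members are irreducible, because their reduction is. ∎

## 8. Generic vanishing

Fix the family of Lemma 6, with ring $R$. Say that a property holds for *general* $V$ if it holds at all periodic points outside the zero set of a nonzero element of $R\otimes_{\mathcal O}\overline{\mathbb Q}_\ell$. By Lemma 5(3), finitely many such properties hold simultaneously for some periodic $V$.

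For $\epsilon\in\{\pm\}^r$, let $V^\epsilon=\boxtimes_iV^{\epsilon_i}$, where $V^+=V$ and $V^-=V^\vee$. Put
$$b(r)=\max(r-d,\,2d).$$

**Theorem 7.** Let $\mathcal P\in{}^pD^{\le0}(\bar U^r)$ come from a mixed complex over a finite field. For general $V$,
$$H^i_c(\bar U^r,\mathcal P\otimes V^\epsilon)=0\qquad\text{for }i>b(r).$$

The proof combines the derivative argument of Green–Lazarsfeld [GL] with hard Lefschetz. Compare [BSS] for rank one local systems on abelian varieties.

*Proof.* We induct on $r$. The groups always vanish for $i>r$ [BBD, 4.2.4], so assume $r>2d$. By dévissage, assume that $\mathcal P$ is perverse and pure.

For periodic $V$, let $\mathcal M$ be the intermediate extension of $\mathcal P\otimes V^\epsilon$ to $\bar X^r$. It is pure. Write
$$H_c^i=H^i_c(\bar U^r,\mathcal P\otimes V^\epsilon),\qquad IH^i=H^i(\bar X^r,\mathcal M).$$

**Step 1: the boundary.**

Up to reordering coordinates, a boundary stratum has the form
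$$Z=\{(s_1,\dots,s_e)\}\times\bar U^{r-e},\qquad e\geq1.$$
Near $Z$, the last $r-e$ factors of $V^\epsilon$ are lisse and can be pulled out of the intermediate extension. So $\mathcal M|_Z=\mathcal P_Z\otimes V^{\epsilon'}$, with $\mathcal P_Z\in{}^pD^{\le-1}(Z)$ mixed.

Intermediate extension is built from direct images and truncations [BBD, 2.1.11]. It therefore commutes with pullback to $\prod_i\bar X_{(s_i)}\times\bar U^{r-e}$, where $\bar X_{(s)}$ denotes the henselization. Consequently, up to geometric isomorphism, $\mathcal P_Z$ depends only on $\mathcal P$, $\epsilon$ and the $\mathcal R_{s_i}$. It does not depend on $V$.

By induction, for general $V$ we have $H^i_c(Z,\mathcal M)=0$ for $i\ge b(r)$, on every boundary stratum. Hence
$$H^i_c\to IH^i\ \text{ is surjective for }i\ge b(r)\text{ and bijective for }i>b(r).\tag{6}$$

**Step 2: a relation between operators.**

The space $H^2_c(\bar U,\mathrm{End}\,V)$ is spanned by $\eta=[\mathrm{point}]\cdot\mathrm{id}$. Lift a symplectic basis of $H^1(\bar X,j_*\mathrm{End}\,V)$ to classes
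$$\xi_a,\ \xi'_a\in H^1_c(\bar U,\mathrm{End}\,V),\qquad1\le a\le d.$$
We normalize so that $\xi_a\xi'_a=-\xi'_a\xi_a=\eta$. All other products of two of the classes $\xi_a,\xi_a',\eta$ vanish. For $V^\vee$ we use the negative transposes of $\xi_a$ and $\xi'_a$, which satisfy the same relations.

Where the $i$-th coordinate lies in $\bar U$, the complex $\mathcal M$ has $\mathrm{pr}_i^*V^{\epsilon_i}$ as a tensor factor. By adjunction we obtain maps
$$\mathrm{pr}_i^*(j_!\mathrm{End}\,V^{\epsilon_i})\otimes\mathcal M\to\mathcal M.$$
These actions are associative and commute with one another. Indeed, by adjunction this can be checked where the relevant coordinates lie in $\bar U$.

So we get operators $\xi_a^{(i)},\xi_a'^{(i)},\eta^{(i)}$ on $IH^*$, and compatibly on $H^*_c$. Operators with different superscripts commute in the graded sense. Put
$$\Xi_a=\sum_i\xi_a^{(i)},\qquad\Xi'_a=\sum_i\xi_a'^{(i)},\qquad\Lambda=\sum_i\eta^{(i)}.$$
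The operator $\Lambda$ is cup product with an ample class on $\bar X^r$.

These operators satisfy Macdonald's relation for a curve of genus $d$ [Ma2]:
$$\Lambda^{r-2d+1}\prod_{a=1}^d(\Xi_a\Xi'_a-\Lambda)=0.$$
To check it, note that $\Xi_a\Xi_a'-\Lambda=\sum_{i\ne i'}\xi_a^{(i)}\xi_a'^{(i')}$. A nonzero monomial in the expansion would need $(r-2d+1)+2d=r+1$ distinct superscripts, and only $r$ are available.

Expanding the product gives operators $\theta_a$ with
$$\Lambda^{r-d+1}=\sum_a\Xi_a\theta_a.\tag{7}$$

**Step 3: for general $V$, each $\Xi_a$ acts as zero on $H^*_c$.**

Let $\mathcal V$ be the universal sheaf over $R$. Enlarge $\mathcal O$ and choose an integral model of $\mathcal P$. Then $R\Gamma_c(\bar U^r,\mathcal P\otimes\mathcal V^\epsilon)$ is a perfect complex over $R$, and its formation commutes with specialization. After inverting a nonzero element of $R$, its cohomology modules are free.

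At a point $V$ of this open set, every cohomology class lifts along every tangent vector. So all the first-order connecting maps vanish.

By Lemma 5(2), the image of $\xi_a$ in parabolic cohomology is a tangent vector. By the Leibniz rule, its connecting map is $\pm\Xi_a$.

**Step 4: hard Lefschetz.**

Let $V$ be general and $w>b(r)$. By (6), $H^{w-1}_c$ surjects onto $IH^{w-1}$. By Step 3, each $\Xi_a:IH^{w-1}\to IH^w$ is therefore zero.

Since $w\geq r-d+1$, relation (7) shows that $\Lambda^w:IH^{-w}\to IH^w$ is zero. By hard Lefschetz [BBD, 5.4.10] it is an isomorphism. Hence $IH^w=0$, and (6) gives $H^w_c=0$. ∎

## 9. Proofs of Theorems B and C

### The lower bound

We show that $N(m)\gg Q^d$ for all large multiples $m$ of some integer. For $d=0$ this is the hypothesis of Theorem B.

Suppose $d>0$ and put $r=4d$, so that $b(r)=r-d$. Use the inner product given by counting measure on $U^r(k_m)$, and let
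$$\Phi(y)=\sum_{V'\in E_m}t_{V'}(y).$$

For $V,V'\in E_m$ with Weil structures of weight zero,
$$\langle t_V,t_{V'}\rangle=\Big|\sum_{x\in U(k_m)}t_V(x)\overline{t_{V'}(x)}\Big|^{r}.$$
By (W), this is $(1+o(1))Q^r$ if $V=V'$, and uniformly $O(Q^{r/2})$ otherwise. It is always nonnegative. Together with Proposition 4, this gives
$$\|\Phi\|^2\ll N(m)Q^r,\qquad\langle\Phi,t_V\rangle\ge(1-o(1))Q^r\quad(V\in E_m).\tag{8}$$

By Proposition 2, $\Phi=t_{\mathcal K}+O(Q^{-1})$ for some $\mathcal K$. For sufficiently divisible $m$, decompose
$$t_{\mathcal K}=\sum_i\kappa_i(m)\,t_{\mathcal P_i}.$$
Here the $\mathcal P_i$ are finitely many fixed perverse sheaves that are pure of weight zero, geometrically simple, and pairwise geometrically non-isomorphic. Their trace functions are orthonormal up to $O(Q^{-1/2})$ [SFFK, §7]. So (8) gives
$$|\kappa_i(m)|\ll N(m)^{1/2}Q^{r/2}.$$

Choose one periodic $V$ that satisfies Theorem 7 for all the $\mathcal P_i$, with $\epsilon=(-,+,\dots,-,+)$. The nonzero groups $H^\nu_c(\bar U^r,\mathcal P_i\otimes V^\epsilon)$ have weights at most $\nu\le r-d$. Hence
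$$\langle t_{\mathcal P_i},t_V\rangle=O(Q^{(r-d)/2}).$$
Let $m$ also be divisible by the period of $V$. Then (8) yields
$$Q^r\ll N(m)^{1/2}\,Q^{r/2}\,Q^{(r-d)/2},$$
that is, $N(m)\gg Q^d$.

### Proof of Theorem B

Return to the original field $k$. By Theorem A, $N(m)=\sum_\gamma n_\gamma\gamma^m$, with distinct Weil numbers $\gamma$ and nonzero integers $n_\gamma$.

Proposition 4 gives $|\gamma|\le q^d$ for every $\gamma$. The lower bound gives equality for at least one. Put
$$\varphi(m)=\sum_{|\gamma|=q^d}n_\gamma(\gamma/q^d)^m=N(m)Q^{-d}+O(Q^{-1/2}).$$

The mean value of $|\varphi(m)|^2$ is $\sum_{|\gamma|=q^d}n_\gamma^2$. By Proposition 4 it is at most one. So $\varphi$ has a single term, with coefficient $\pm1$, and $|\varphi(m)|=1$ for all $m$. Since $N(m)\ge0$, we conclude that $N(m)Q^{-d}=1+O(Q^{-1/2})$. ∎

### Proof of Theorem C

Abe's theorem [Ab, 4.2.2] and (L) give a bijection between irreducible overconvergent $F$-isocrystals on $U_m$ and irreducible $\ell$-adic Weil sheaves on $U_m$. The bijection respects constant twists. It therefore matches the objects that remain irreducible when the Frobenius structure is forgotten. It also preserves the Frobenius-semisimplified local Weil–Deligne representations [KZ, §4.4].

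By the $p$-adic local monodromy theorem [An], a Robba fibre that admits a Frobenius structure is classified over $\overline{\mathbb Q}_p$ by its inertia representation together with its monodromy operator. Under this classification, the irregularity equals the Swan conductor.

So the $p$-adic and $\ell$-adic counts agree, and so do the numbers (1). This proves Theorems A and B for isocrystals.

Now let $M$ be as in the statement, and let the $\mathcal R_s$ be its Robba fibres. Enlarge $k$ so that $M$ has a $q$-Frobenius structure. The index formula [Ag, §5.4] gives $\dim H^1_p(\mathrm{End}\,M)=2d$.

If $d>0$, then $N(m)\to\infty$. So infinitely many isocrystals have the same Robba fibres as $M$, and $M$ is not physically rigid. If $d=0$, then $M$ is physically rigid by [Cr, Theorem 1]. ∎
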